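# Five Queues for Bipartite Planar Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a queue layout of a graph, the vertices are linearly ordered and the edges are split into queues, none of which contains two nested edges. Förster et al. [WADS 2023] stated that 28 queues suffice for every bipartite planar graph, and the best bound so far is 22 [Pupyrev, arXiv 2026]. Both arguments refine a combination of the planar product structure theorem with queue layouts of planar 3-trees. We give a short, self-contained proof that uses neither ingredient and needs only 5 queues. With a small modification, the construction lays out every planar graph in 10 queues, where the previous bound was 33.

## 1 Introduction

Queue layouts go back to Heath, Leighton and Rosenberg [8, 9], who conjectured in 1992 that planar graphs have bounded queue number. Dujmović, Joret, Micek, Morin, Ueckerdt and Wood [4] confirmed this with a bound of 49. They use Sperner's lemma to partition a triangulation into *tripods*, so that the quotient is a planar graph of treewidth at most 3. They then lift the 5-queue layout of Alam et al. [1] from the quotient to the original graph.

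Later bounds come from tuning this argument. Bekos, Gronemann and Raftopoulou [2] reordered the paths of each tripod to claim a bound of 42. From their analysis, Förster, Kaufmann, Merker, Pupyrev and Raftopoulou [7] derived the bound 28 for bipartite planar graphs. A preprint by Förster [6] replaces tripods by bipods and reports 38 for planar and 25 for bipartite planar graphs. Recently, Pupyrev [11] found a gap in Lemma 6 of [2], which is also used in [7]. He then obtained the bounds 33 and 22 by extending the layout of planar 3-trees to embedded multigraphs and reordering the tripods differently [12]. The known lower bounds are 4 for planar graphs [1] and 3 for bipartite planar graphs [7].

**Results.** We prove the main theorem of [7] from scratch, with a smaller constant.

**Theorem 1.** *Every bipartite planar graph admits a 5-queue layout.*

Besides the bound 28, this implies the other two queue number upper bounds of [7], namely 21 for stacked quadrangulations and 5 for 2-degenerate quadrangulations. Edges inside a BFS-layer can be handled by five more queues.

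**Theorem 2.** *Every planar graph admits a 10-queue layout.*

The proof repeats one operation. We cut a piece of the graph in two, and on each side we remove the ends of the cut edges together with *all* their ancestors in the BFS-layering. Each removed set has a planar drawing that respects the layers. What remains lies in the faces of these drawings, and a face has at most two vertices per layer. No triangulation, Sperner's lemma, treewidth or earlier layout theorem is needed.

Several ideas are borrowed. Recursing into regions bounded by few earlier parts, and sorting the vertices by layer first, follow [4]. Listing parts breadth-first, in the order of their attachments, is the method of [1, 5, 14]. Closest in spirit is the layout of 2-degenerate quadrangulations in [7], which also uses leveled planar parts and the order of their faces. Keeping parallel edges and their rotation under contraction is central in [12]. The new ingredient is the decomposition in Section 3.

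**Outline.** Section 2 fixes notation and recalls a fact about upward drawings. We decompose the graph in Section 3 and prove Theorem 1 in Section 4. Section 5 contains the changes needed for Theorem 2.

## 2 Preliminaries

### 2.1 Definitions

**Queue layouts.** Given a vertex order $\prec$, an edge with ends $a,d$ *nests* an edge with ends $b,c$ if $a\prec b\prec c\prec d$. A *queue* is a set of edges none of which nests another. A *$k$-queue layout* is a vertex order together with a partition of the edges into $k$ queues. The least such $k$ is the *queue number*.

**Layers.** Layouts of components can be concatenated, so let $G$ be a connected plane graph with $n\ge 2$ vertices. Fix a vertex $r$ on the outer face. The *layer* $\lambda(v)$ of a vertex $v$ is its distance from $r$.

Until Section 5, $G$ is bipartite. Then every edge joins two consecutive layers, and we direct it from its *tail* on the lower layer to its *head* on the higher one. Every vertex other than $r$ is the head of some edge.

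**Frames.** A *frame* is a loopless plane multigraph whose outer face is bounded by two parallel edges, designated as the *left rim* and the *right rim*. Their ends are the *poles*. The edges at a pole are ordered *from left to right* by walking around the pole, inside the frame, from the left rim to the right rim.

To *contract* a connected vertex set, we contract a fixed spanning tree of it and delete the resulting loops. This preserves the cyclic order of the surviving edges that met at any one vertex.

### 2.2 Upward Drawings

The following property of planar $st$-graphs is classical [3, 10, 13]. We include its short proof.

**Lemma 3.** *Let $K$ be a directed frame whose poles $s$ and $t$ are its only source and only sink, and let $y\colon V(K)\to\mathbb R$ increase along every edge. Then $K$ can be redrawn, with the same faces and with the left rim on the left, so that each vertex $v$ is at height $y(v)$, each edge is a $y$-monotone curve, and the following hold.*

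* *(a) Every inner face is the area between two directed paths with common ends, its* left side *and its* right side.
* *(b) The inner faces can be ordered so that, whenever $f$ precedes $f'$, no point of $f'$ lies strictly to the left of a point of $f$ at the same height. Here faces include their boundaries.*

*Proof.* Start by drawing the two rims. As long as some edge is not drawn, extend it backwards and forwards until a drawn vertex is reached in each direction. This is possible because the only source and the only sink are drawn.

The resulting directed path runs through an inner face $f$ of the drawn subgraph, from a lower to a higher boundary vertex. By (a), we can draw it inside $f$ as a $y$-monotone curve, with its vertices at the prescribed heights. It splits $f$ into a left and a right face, both satisfying (a).

In the order of the faces, replace $f$ by the left face followed by the right face. Both are contained in $f$, so (b) holds between them and all other faces. It also holds between the two, since a horizontal line that meets both of them meets the new path. ∎

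## 3 Regions and Shells

A *region* $R$ is a frame with poles $p$ and $q$ such that

* its other vertices form a nonempty set $C\subseteq V(G)\setminus\{r\}$, and
* its edges other than the rims are exactly the edges of $G$ with head in $C$.

If the tail of such an edge is in $C$, the edge keeps both its ends. Otherwise it starts at $p$ or at $q$, and we call it a *$p$-edge* or a *$q$-edge* of $R$. The words *head* and *tail* always refer to the original ends in $G$.

We partition $V(G)$ into sets called *shells*, and each region is a *child* of one shell. The first shell is $\{r\}$. Its only child is the *initial region*, obtained from $G$ by setting $q=r$ and adding a new vertex $p$ with two rims that enclose $G$. The initial region has no $p$-edges.

Every region $R$ is processed in three steps.

**Step 1: Cutting.** Let $W_p$ be the set of vertices of $C$ that can be reached from $p$ by a directed path of non-rim edges, and let $W_q=C\setminus W_p$. An edge entering $W_q$ starts in $W_q\cup\{q\}$. By following edges backwards, we see that every vertex of $W_q$ can be reached from $q$ within $W_q\cup\{q\}$. Hence both *halves* $W_p\cup\{p\}$ and $W_q\cup\{q\}$ are connected.

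The non-rim edges between the halves are the *cut edges* of $R$. All of them have their head in $W_p$. Contracting both halves turns them into parallel edges between the rims. Their order from left to right is the *cut order*.

**Step 2: Taking shells.** For each $s\in\{p,q\}$, obtain a frame $M_s$ from $R$ by contracting the half that does not contain $s$ to a vertex $t$. In $M_s$, direct all edges at $t$ towards $t$.

If $W_s$ is nonempty but contains no neighbor of $t$, add a dummy edge from some $v\in W_s$ to $t$. This can be done without crossings: among the edges at $s$, an edge to $t$ is next to an edge to some $v\in W_s$, so $v$ and $t$ share an inner face.

The *$s$-shell* of $R$ is
$$Z_s(R)=\{v\in W_s : M_s \text{ contains a directed path from } v \text{ to } t\}.$$
It is empty only if $W_s$ is. Empty shells are kept as distinct objects without children. Every end of a cut edge, other than $q$, lies in one of the two shells of $R$.

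Let $K_s$ be the subgraph of $M_s$ induced by $Z_s(R)\cup\{s,t\}$. By the definition of the shell,

$$\text{every edge of } M_s \text{ that enters a vertex of } K_s \text{ belongs to } K_s. \tag{$*$}$$

Thus $s$ is the only source of $K_s$, and clearly $t$ is its only sink. Draw $K_s$ by Lemma 3, with $y(s)=0$, $y(t)=n$, and $y=\lambda$ on the shell. This orders the vertices of the shell on each layer from left to right.

**Step 3: Filling the faces.** Each inner face $f$ of $K_s$ that has vertices of $M_s$ in its interior yields a child of $Z_s(R)$, as follows. Take the boundary of $f$ and the part of $M_s$ inside it.

* If $s$ lies on $f$, it is the lowest vertex of $f$ and becomes the new pole $p$. Otherwise, subdivide a boundary edge at the lowest vertex of $f$, and let the subdivision vertex be the new pole $p$.
* The rest of the boundary is a path that runs up the left side of $f$ and down the right side. Contract it to the new pole $q$.

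The two boundary edges at the new pole $p$ become the rims. The left rim is the one at the start of the path.

The result is a region. Indeed, by $(*)$, every edge inside $f$ is an edge of $G$ with its head inside $f$. Conversely, an edge of $G$ with its head inside $f$ is not a cut edge, as its head is not in a shell of $R$. So it appears unchanged in $M_s$, where it lies inside $f$.

Every vertex of $C$ goes to exactly one shell of $R$ or exactly one child, and at least one of the two shells is nonempty. Hence the recursion terminates, and the shells partition $V(G)$.

We call a $q$-edge of a child *left* if its tail lies on the left side of $f$, and *right* otherwise. All $q$-edges of the initial region are left. In every region, two left $q$-edges with tails on the same layer have the same tail, and likewise for two right $q$-edges.

**Lemma 4.** *Let $R$ be a region and $s\in\{p,q\}$.*

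* *(i) For every child of $Z_s(R)$, its $p$-edges are $s$-edges of $R$. Its $q$-edges have their tails in $Z_s(R)$, on the boundary of its face.*
* *(ii) Let $e,e'$ be cut edges of $R$ with ends $x,x'\in Z_s(R)$ on the same layer. If $x$ is left of $x'$, then $e$ precedes $e'$ in the cut order.*
* *(iii) Let $e,e'$ be cut edges of $R$ that are $q$-edges, with tails $u,u'$ on the same layer. If $u$ is left of $u'$ in their shell, then $e$ precedes $e'$ in the cut order.*

*Proof.* Part (i) holds by Step 3, as no edge of $M_s$ leaves $t$.

In (ii), the edges $e,e'$ are drawn in $K_s$ as noncrossing monotone curves from $x,x'$ to $t$. So $e$ is left of $e'$ at $t$. Contracting the remaining half does not change the order at $t$, which is therefore the cut order.

In (iii), the region is not the initial one, since $u\ne u'$. So it comes from a face with $u$ on its left side and $u'$ on its right side. The path contracted in Step 3 visits $u$ before $u'$, and thus $e$ is left of $e'$ at $q$. The contractions in Step 1 preserve this order. ∎

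## 4 Queue Layouts

### 4.1 Vertex Order

We build a list of shells and a list of regions, and write $<$ for the order in either list. Whenever a shell is appended to the first list, its children are appended to the second, in the face order of Lemma 3(b). Start with the shell $\{r\}$ and repeat the following rule until all shells are listed.

> If some listed region has an unlisted $p$-shell, append the $p$-shell of the first such region. Otherwise, append the $q$-shell of the first listed region whose $q$-shell is unlisted.

The order $\prec$ sorts the vertices of $G$ first by layer, then by the position of their shell in the list, and then from left to right.

The *phase* of a region $H$ consists of $Z_q(H)$ and the $p$-shells listed between it and the next $q$-shell (or the end of the list). The only shells in no phase are $\{r\}$ and the empty $p$-shell of the initial region.

**Lemma 5.** *The lists have the following properties.*

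* *(i) If $R<R'$, then $Z_p(R)<Z_p(R')$ and $Z_q(R)<Z_q(R')$. In particular, the phases appear in the order of their regions.*
* *(ii) If $R<R'$ and $u,u'$ are tails of $q$-edges of $R,R'$, respectively, on the same layer, then $u\preceq u'$.*
* *(iii) If $Z_s(R)$ is in the phase of $H$, then every $s$-edge of $R$ is a $q$-edge of $H$.*

*Proof.* Part (i) holds because the rule always takes the first eligible region.

For (ii), let $R,R'$ be children of the shells $Z,Z'$. Then $u\in Z$, $u'\in Z'$, and $Z\le Z'$. If $Z<Z'$, then $u\prec u'$. If $Z=Z'$, then $u,u'$ lie on the faces of $R,R'$ by Lemma 4(i), and Lemma 3(b) applies.

We prove (iii) by induction along the phase. For its first shell, $R=H$ and $s=q$. Every later shell is a $p$-shell $Z_p(R)$. When the phase began, all listed regions already had their $p$-shells listed. So $R$ was listed during the phase, as a child of an earlier shell $Z_{s'}(R')$ of the phase. The $p$-edges of $R$ are $s'$-edges of $R'$ by Lemma 4(i), and these are $q$-edges of $H$ by induction. ∎

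### 4.2 Edge Assignment

Consider an edge $e$ of $G$, and let $Z_s(R)$ be the shell containing its head. If $e$ is a cut edge of $R$, then $s=p$, and $e$ starts in $Z_q(R)$ or at $q$. Otherwise, by $(*)$, it starts in $Z_s(R)$ or at $s$. In the very last case, Lemma 5(iii) shows that $e$ is a $q$-edge of the region $H$ whose phase contains $Z_s(R)$. Hence $e$ belongs to exactly one of five classes.

* **Q.1** Both ends of $e$ lie in $Z_s(R)$.
* **Q.2** $e$ is a cut edge from $Z_q(R)$ to $Z_p(R)$.
* **Q.3** $e$ is a cut edge from the pole $q$ of $R$ to $Z_p(R)$.
* **Q.4** $e$ is an $s$-edge of $R$ and a left $q$-edge of $H$.
* **Q.5** $e$ is an $s$-edge of $R$ and a right $q$-edge of $H$.

**Lemma 6.** *Let $e=(u,v)$ and $e'=(u',v')$ be edges of the same class with $\lambda(u)=\lambda(u')$ and $\lambda(v)=\lambda(v')$. Then $u\prec u'$ and $v'\prec v$ cannot both hold.*

*Proof.* Suppose that both hold.

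*Class Q.1.* The shell of $e$ is not after that of $e'$ since $u\prec u'$, and not before it since $v'\prec v$. So both edges lie in the same shell. But then they cross in its drawing, a contradiction.

*Classes Q.2 and Q.3.* Let $v\in Z_p(R)$ and $v'\in Z_p(R')$. From $v'\prec v$ and Lemma 5(i) we get $R'\le R$. If $R'<R$, then $u'\preceq u$, by Lemma 5(i) for Q.2 and by Lemma 5(ii) for Q.3. Thus $R=R'$.

Now $u\prec u'$ implies that $e$ precedes $e'$ in the cut order, by Lemma 4(ii) for Q.2 and by Lemma 4(iii) for Q.3. However, $v'\prec v$ implies the opposite by Lemma 4(ii).

*Classes Q.4 and Q.5.* Let the shells of $v,v'$ be in the phases of $H,H'$, so that $e,e'$ are $q$-edges of $H,H'$. From $v'\prec v$ and Lemma 5(i) we get $H'\le H$. If $H'<H$, then $u'\preceq u$ by Lemma 5(ii). If $H'=H$, then $u'=u$, because the edges are both left or both right. Either way, this contradicts $u\prec u'$. ∎

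*Proof of Theorem 1.* Suppose that $(u,v)$ nests $(u',v')$, that is, $u\prec u'\prec v'\prec v$. Then
$$\lambda(u)\le\lambda(u')=\lambda(v')-1\le\lambda(v)-1=\lambda(u).$$
So the two tails share a layer, and so do the two heads. By Lemma 6, the edges are in different classes. Hence each of Q.1 to Q.5 is a queue. ∎

## 5 General Planar Graphs

If $G$ is not bipartite, there are also *flat* edges, whose ends lie on the same layer. We leave each of them undirected until the recursion separates its ends.

*Proof of Theorem 2.* The non-rim edges of a region are now the directed edges with head in $C$ and the undirected edges with an end in $C$. We maintain the invariant that an edge of the region is undirected if and only if it is flat and has both ends in $C$. This holds for the initial region. Directed paths use directed edges only, and we amend the three steps as follows.

1. Once $W_p$ and $W_q$ are determined, direct all undirected edges between them towards $W_p$. They are cut edges.
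2. Let $K_s$ consist only of the directed edges of $M_s$ on $Z_s(R)\cup\{s,t\}$. By the invariant, $y$ still increases along every edge of $K_s$.
3. Before forming the children, set aside all undirected edges with both ends in $Z_s(R)$. Direct those with exactly one end in $Z_s(R)$ away from the shell, so that they become $q$-edges of children.

Every edge that is still undirected and was not set aside has both ends inside one face of $K_s$. So the children are regions and satisfy the invariant.

The proofs of Lemmas 4 to 6 and the classification into Q.1 to Q.5 now apply verbatim to the directed edges. In particular, the proof of Lemma 6 never uses that $\lambda(v)=\lambda(u)+1$. The non-flat edges therefore form five queues, as before.

The directed flat edges lie in Q.2 to Q.5. If one of them nests another, then all four ends lie on one layer, and the two tails appear in the opposite order to the two heads. By Lemma 6, such edges are in different classes. So four further queues suffice for the directed flat edges.

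Finally, an edge that was set aside runs through a face of $K_s$ and joins two of its boundary vertices on the same layer. By Lemma 3(a), these two vertices are consecutive in $\prec$, so the edge nests no other edge. The edges set aside thus form one last queue, and the total is $5+4+1=10$. ∎

## 6 Open Questions

We close with three questions left open by the new bounds.

* Is the queue number of bipartite planar graphs 3, 4 or 5?
* The queue number of planar graphs lies between 4 and 10. Can flat edges share queues with the other edges?
* Does the decomposition into shells also give a simpler or better bound on the track number of planar graphs?
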